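# Computing the partition function of a quantum ferromagnet in a magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial time approximation scheme for the partition function of a spin-1/2 quantum ferromagnet on an arbitrary weighted graph. The field at each site must be at least a fixed fraction of the temperature and of the total interaction at that site. The fraction may be arbitrarily small, and the exponent in the running time does not depend on the degrees. We deduce a polynomial time algorithm for the ground state energy in a field, and a deterministic $(1+\delta)$-approximation of the value of Quantum Max-Cut on weighted bipartite graphs in $n^{O(1)}(1/\delta)^{O(1/\delta)}$ time.

## 1. Introduction and main results

**(1.1) Quantum ferromagnets.** Let $X_v,Y_v,Z_v$ be the Pauli matrices acting on the $v$-th factor of $(\mathbb C^2)^{\otimes n}$, with $Z|0\rangle=|0\rangle$. For real coefficients, let

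$$V=\sum_{u<v}\bigl(J^x_{uv}X_uX_v+J^y_{uv}Y_uY_v+J^z_{uv}Z_uZ_v\bigr)+\sum_v\bigl(h^x_vX_v+h^y_vY_v\bigr),\qquad H=-V-\sum_v h_vZ_v .$$

We call $H$ *ferromagnetic* if

$$J^z_{uv}\ge\max\{|J^x_{uv}|,|J^y_{uv}|\}\quad\text{and}\quad h_v\ge0\qquad\text{for all } u,v. \tag{1.1.1}$$

Its *partition function* at inverse temperature $\beta>0$ is $P(H,\beta)=\operatorname{tr}e^{-\beta H}$, and its smallest eigenvalue is the *ground state energy*. Here are three examples.

*(1.1.2) The Heisenberg model.* This is the case $J^x=J^y=J^z$. The XXZ model has $J^x=J^y$.

*(1.1.3) The transverse field Ising model.* Here $J^x=J^y=0$. If the transverse fields $h^x,h^y$ vanish too, we get the classical Ising model.

*(1.1.4) Quantum Max-Cut.* Given edge weights $w_{uv}\ge0$, the problem asks for the largest eigenvalue of

$$\tfrac14\sum w_{uv}(I-X_uX_v-Y_uY_v-Z_uZ_v).$$

On a bipartite graph, conjugating one side by $Y$ turns this operator into $\frac14\sum w_{uv}(I+X_uX_v-Y_uY_v+Z_uZ_v)$. On an arbitrary graph the latter is called the EPR Hamiltonian, see [Ki23]. It equals $\frac14\sum w_{uv}I-H$ for a ferromagnetic $H$. The state $|0\dots0\rangle$ shows that its largest eigenvalue is at least $\frac12\sum w_{uv}$.

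**(1.2) Earlier work.** Asano [As70] and Suzuki and Fisher [SF71] extended the Lee–Yang theorem to these Hamiltonians. The absence of complex zeros allows one to approximate the logarithm of a partition function by interpolation [BS17], [Ba16]. In this way Harrow, Mehraban and Soleimanifar [H+20] obtained an algorithm for the ferromagnetic XXZ model in a field, of quasi-polynomial complexity. Wong, Bravyi, Gosset and Liu [W+26] developed the Lee–Yang property of quantum states further, again with quasi-polynomial bounds. This leaves the question whether polynomial time suffices.

On graphs of bounded degree, one can save time by enumerating connected clusters [PR17]. This gives polynomial algorithms for the classical Ising model in a field [L+19], for quantum systems at high temperature [MH21], and for ground states of weakly interacting qubits [B+08]. The exponent grows with the degree, so the enumeration is not polynomial for long-range interactions. Randomized polynomial algorithms are known for some ferromagnets without a sign problem [Br15], [BG17].

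Recently Yin and Zhang [YZ26] removed the dependence on the degree for the classical hard-core, Ising and coloring models in uniqueness regimes. Their compression of sums of products is an essential ingredient below.

**(1.3) Our results.** Let

$$\Lambda_v=|h^x_v|+|h^y_v|+\sum_{u\ne v}\bigl(|J^x_{uv}|+|J^y_{uv}|+|J^z_{uv}|\bigr),\qquad S=\beta\sum_vh_v .$$

We measure the weakness of the field by a number $\kappa\ge1$ such that

$$\Lambda_v+1/\beta\le\kappa h_v\qquad\text{for all }v. \tag{1.3.1}$$

Running times count arithmetic operations, comparisons and evaluations of elementary functions. All implied constants are absolute.

**(1.4) Theorem.** *There is a deterministic algorithm which, given a ferromagnetic $H$, numbers $\beta,\kappa$ satisfying (1.3.1), and $0<\delta\le1/2$, computes $\ln P(H,\beta)$ within an additive error of $\delta S$ in time*

$$(n+S)^{O(1)}(\kappa/\delta)^{O(\kappa)} .$$

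*In particular, for every fixed $\kappa$, it approximates $P(H,\beta)$ within relative error $\epsilon$ in time polynomial in $n$, $S$ and $1/\epsilon$.*

For example, consider a Heisenberg model with $\sum_uJ^z_{uv}\le1$ for all $v$, in a uniform field $h>0$. We can take $\kappa=\max\{1,(3+1/\beta)/h\}$, however many neighbors a site has and however low the temperature is.

**(1.5) Corollary.** *Let $H\ne0$ be ferromagnetic and let $W$ be the sum of the absolute values of its coefficients.*

1. *If $\Lambda_v\le\kappa h_v$ for all $v$, the ground state energy can be computed deterministically within $\epsilon$ in $\bigl(\kappa(n+W/\epsilon)\bigr)^{O(\kappa)}$ time.*
2. *With no assumption on the field, it can be computed deterministically within $\delta W$ in $n^{O(1)}(1/\delta)^{O(1/\delta)}$ time.*

By (1.1.4), Part 2 approximates the value of bipartite Quantum Max-Cut, and of the EPR Hamiltonian on any weighted graph, within a factor of $1+\delta$.

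To our knowledge, Theorem 1.4 is the first polynomial time bound for this class without a restriction on the degrees. The exponent is linear in $\kappa$, so we do not obtain a fully polynomial scheme in zero field.

**(1.6) The idea of the algorithm.** Let $N_v=(I-Z_v)/2$. We multiply the field by a parameter $s$ and define

$$Q(s)=\operatorname{tr}\exp\Bigl(\beta V-2s\beta\sum_vh_vN_v\Bigr),\qquad G(s)=\frac1S\ln Q(s).$$

Then $\ln P(H,\beta)=S(G(1)+1)$. We compute $G$ at several large real values of $s$ and extrapolate to $s=1$. The extrapolation rests on the Lee–Yang theorem and on a classical interpolation formula.

**(1.7) Theorem** ([As70], [SF71])**.** *If $H$ is ferromagnetic and all $h_v>0$, then $Q(s)\ne0$ for $\Re s>0$.*

**(1.8) Lemma.** *Let $\sigma\ge2$, let $m\geq 1$ be an integer and let $s_j=\sigma(1+j/m)$ for $j=1,\dots,m$. There are explicit real numbers $\lambda_j$ with $\sum_j|\lambda_j|\le50^m$ such that*

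$$\Bigl|F(1)-\sum_j\lambda_jF(s_j)\Bigr|\le e^{-m/(2\sigma)}$$

*for every $F$ that is analytic and satisfies $|F|\le1$ in the half-plane $\Re s>0$.*

The main work is to compute in a strong field. Ferromagnetism plays no role in this step.

**(1.9) Theorem.** *There is an absolute constant $\sigma_0\ge2$ such that, whenever (1.3.1) holds and $\sigma_0\kappa\le s\le2\sigma_0\kappa$, the value $G(s)$ can be computed deterministically within $\delta$ in time polynomial in $n$, $S$, $\kappa$ and $1/\delta$.*

We prove Lemma 1.8, Theorem 1.4 and Corollary 1.5 in Section 2, and Theorem 1.9 in Section 3. Since we need site-dependent fields, we recall a proof of Theorem 1.7 in Section 4.

## 2. The algorithm

**(2.1) Proof of Lemma 1.8.** Let $B(s)=\prod_j(s-s_j)/(s+s_j)$, so that $|B|=1$ on the imaginary axis and at infinity. We integrate $F(s)/\bigl(B(s)(s^2-1)\bigr)$ along a vertical line approaching that axis from the right. Since $\frac1{2\pi}\int_{\mathbb R}(1+y^2)^{-1}dy=\frac12$, the residue theorem gives

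$$\left|\frac{F(1)}{2B(1)}+\sum_j\frac{F(s_j)}{B'(s_j)(s_j^2-1)}\right|\le\frac12 .$$

Set $\lambda_j=-2B(1)/\bigl(B'(s_j)(s_j^2-1)\bigr)$. The error is then at most

$$|B(1)|\le\Bigl(1-\frac{2}{2\sigma+1}\Bigr)^m\le e^{-m/(2\sigma)} .$$

Moreover,

$$|B'(s_j)|\ge\frac1{2s_j}\cdot\frac{(j-1)!\,(m-j)!}{(4m)^{m-1}}\ge\frac1{2s_j}\cdot\frac{(m-1)!}{(8m)^{m-1}}\ge\frac1{2s_j\,8^{m-1}e^m}.$$

As $4s_j/(s_j^2-1)\le8/3$, we have $|\lambda_j|\le(8e)^m$ and $\sum_j|\lambda_j|\le(16e)^m\le50^m$. ∎

**(2.2) Proof of Theorem 1.4.** By Theorem 1.7, the function $G$ has an analytic branch in $\Re s>0$ that is real on the real axis. For any matrix $A$, the norm $\|e^A\|$ is at most the exponential of the largest eigenvalue of $(A+A^*)/2$. Hence (1.3.1) gives

$$\ln|Q(s)|\le n\ln2+\beta\|V\|\le\sum_v(1+\beta\Lambda_v)\le\kappa S,$$

so $\Re G\le\kappa$. For real $s>0$, Jensen's inequality gives

$$Q(s)\ge\exp\bigl(\beta\langle0\dots0|V|0\dots0\rangle\bigr)\ge1,$$

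so $0\le G(s)\le\kappa$. Therefore $F=1/(\kappa+1-G)$ satisfies the hypothesis of Lemma 1.8. On the positive axis it takes values in $[1/(\kappa+1),1]$.

Put

$$\sigma=\sigma_0\kappa,\qquad \delta_1=\frac{\delta}{2(\kappa+1)^2},\qquad m=\lceil2\sigma\ln(1/\delta_1)\rceil .$$

Using Theorem 1.9, we compute each $G(s_j)$ within $\delta_150^{-m}$ and round the result into $[0,\kappa]$. This gives $F(s_j)$ with the same accuracy. Lemma 1.8 then gives $F(1)$ within $2\delta_1$. After rounding into $[1/(\kappa+1),1]$, we recover $G(1)=\kappa+1-1/F(1)$ within $2\delta_1(\kappa+1)^2=\delta$.

Since $50^m/\delta_1=(\kappa/\delta)^{O(\kappa)}$, the running time is as stated. For relative error $0<\epsilon<1$, take $\delta=\min\{1/2,\epsilon/(2S)\}$. ∎

**(2.3) Proof of Corollary 1.5.** The number $-\beta^{-1}\ln P(H,\beta)$ differs from the ground state energy by at most $n/\beta$.

For Part 1, add $\epsilon/(3n)$ to every $h_v$ and let $\beta=3n/\epsilon$. Then (1.3.1) holds, $S\le n+3nW/\epsilon$, and the energy changes by at most $\epsilon/3$. It suffices to compute $\ln P$ within $1$.

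For Part 2, let $\theta=\delta/6$. Add $\theta(\Lambda_v+W/n)$ to $h_v$ and let $\beta=n/(\theta W)$. Since $\sum_v\Lambda_v\le2W$, the energy changes by at most $3\theta W$. Now (1.3.1) holds with $\kappa=1/\theta$, and $S\le2\beta W=2n/\theta$. Computing $\ln P$ within $\theta S$ gives a total error of at most $3\theta W+\theta W+2\theta W=\delta W$. ∎

## 3. Proof of Theorem 1.9

We write $\ln Q(s)$ in terms of expectations of products of bounded pair interactions over random trees, and we evaluate these expectations without sampling.

The evaluation uses a greedy form of Maurey's sampling argument [Pi81]. The idea of applying it to product functions, whose inner products are found by dynamic programming, is due to Yin and Zhang [YZ26]. In their recursion a vertex interacts with its own history. We need interactions between different branches of a tree as well.

**(3.1) Lemma.** *Let $\zeta_0,\dots,\zeta_r$ be random variables with values in a finite set $\Omega$, where $\zeta_0$ is constant. Suppose that for $j\ge1$ the law of $\zeta_j$ given $\zeta_0,\dots,\zeta_{j-1}$ is a given function of $\zeta_{p(j)}$, for some $p(j)<j$. Let functions $\psi_{ij}:\Omega^2\to\mathbb C$ with $|\psi_{ij}|\le1$ be given. Then*

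$$\mathbf E\prod_{i<j}\psi_{ij}(\zeta_i,\zeta_j)$$

*can be computed deterministically within $\epsilon$ in time polynomial in $r$, $|\Omega|$ and $1/\epsilon$.*

*Proof.* Let $M=\lceil(r/\epsilon)^2\rceil$. We construct probability measures $\mu_r,\dots,\mu_0$ on $\Omega^{r+1}$, where $\mu_r$ is the original law. Each $\mu_j$ has the following form.

- The variables $\zeta_0,\dots,\zeta_j$ have their original joint law.
- The indices greater than $j$ are split into possibly empty sets $A_0,\dots,A_j$.
- Given $\zeta_0,\dots,\zeta_j$, the tuples $\zeta_{A_i}$ are independent, and $\zeta_{A_i}$ is uniform on a stored list of $M$ tuples that depends only on $\zeta_i$.

Under such a measure, the expectation of a product of functions of single coordinates can be computed in polynomial time. One sums over the stored lists and then over $\zeta_j,\dots,\zeta_1$ in turn.

To construct $\mu_{j-1}$, let $i=p(j)$ and $A=A_i\cup\{j\}\cup A_j$. Fix a value $y$ of $\zeta_i$ of positive probability. Given $\zeta_i=y$, the tuple $t=\zeta_A$ is independent of the tuple $\zeta'$ of the remaining coordinates. It has an explicit law $\nu$, supported on at most $|\Omega|M^2$ tuples.

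Write the integrand as $\Psi(\zeta')\phi_t(\zeta')$, where $\phi_t$ collects the factors having an index in $A$. Then $|\Psi|\le1$ and $|\phi_t|\le1$. For fixed $t$, the function $\phi_t$ is a product of functions of single coordinates. Hence we can compute all inner products $\langle\phi_t,\phi_{t'}\rangle$ in $L^2$ of the law of $\zeta'$ given $\zeta_i=y$.

Let $\phi=\mathbf E_\nu\phi_t$. For every $u\in L^2$ we have

$$\mathbf E_\nu\|u+\phi_t-\phi\|^2\le\|u\|^2+1 .$$

So we can choose $t_1,\dots,t_M$ from the support of $\nu$, one at a time, so that $\bigl\|\sum_{l\le k}(\phi_{t_l}-\phi)\bigr\|^2\le k$ for all $k\le M$.

We replace $A_i$ by $A$ and store $t_1,\dots,t_M$ as the list for $\zeta_i=y$. Doing this for every $y$ defines $\mu_{j-1}$. By the Cauchy–Schwarz inequality, the expectation changes by at most $M^{-1/2}$.

The total change is at most $rM^{-1/2}\le\epsilon$. Finally, $\mu_0$ is uniform on a list of $M$ points, so we can evaluate the last expectation directly. ∎

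**(3.2) Cell models.** A *cell model* consists of a finite set of *cells* and a finite set of *items*. Each item $\alpha$ has a complex weight $w_\alpha$ and *meets* one or two cells. For each cell $x$ that it meets, it carries a $2\times2$ matrix $O_{\alpha,x}=X^eZ^{e'}$ with $e,e'\in\{0,1\}$. The items meeting any one cell are linearly ordered.

For a set $A$ of items, define

$$\Phi(A)=\prod_x\Bigl\langle0\Bigm|\prod_{\alpha\in A\text{ meets }x}O_{\alpha,x}\Bigm|0\Bigr\rangle,\qquad w^A=\prod_{\alpha\in A}w_\alpha,\qquad R=\sum_Aw^A\Phi(A),$$

where the matrices are multiplied in the order at $x$. Commuting every $Z$ to the right, we obtain

$$\langle0|X^{e_1}Z^{e_1'}\cdots X^{e_k}Z^{e_k'}|0\rangle=\prod_{i<j}(-1)^{e_i'e_j}\cdot\mathbf E\prod_i\tau^{e_i}, \tag{3.2.1}$$

where $\tau$ is a uniform random sign. This identity expresses the noncommutative product through pair interactions of modulus one.

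**(3.3) Lemma.** *Let $\eta=2^{-8}$. Suppose that a cell model with $c$ cells satisfies*

$$\sum_{\alpha\text{ meets }x}|w_\alpha|\le\eta\qquad\text{for every cell }x .$$

*Then $R\ne0$, and $\ln|R|$ can be computed deterministically within $\epsilon c$ in time polynomial in the size of the model and $1/\epsilon$.*

*Proof.* For a set $U$ of cells, let $R(U)$ be the sum defining $R$ restricted to sets of items that do not meet $U$. We show that, for every cell $x$,

$$R(\{x\})=\rho\,R(\emptyset)\quad\text{with}\quad|\rho-1|\le2/7, \tag{3.3.1}$$

and that $\rho$ can be computed within $\epsilon/2$. We may assume that $\epsilon\le1/4$, in which case this gives $\ln|\rho|$ within $\epsilon$. Deleting the items that meet a cell preserves the hypothesis, and a model without items has $R=1$. So the lemma follows by treating the cells one after another.

*Step 1: a recursion.* Call two items adjacent if they meet a common cell. Splitting off the connected component at $x$, we obtain the Kirkwood–Salsburg equation in the form of [GK71]:

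$$R(U\cup\{x\})=R(U)-\sum_\gamma w^\gamma\Phi(\gamma)\,R\bigl(U\cup\operatorname{supp}\gamma\bigr). \tag{3.3.2}$$

Here $\gamma$ ranges over the non-empty connected sets of items that meet $x$ and do not meet $U$, and $\operatorname{supp}\gamma$ is the set of cells met by $\gamma$. The equation also holds when $x\in U$, since the sum is then empty.

*Step 2: iterating the recursion.* Fix a linear order on all items. We maintain a stack and a queue of cells, with repetitions allowed. Initially the stack contains $x$ and the queue is empty.

When the queue is empty, two moves are available.

- **(P)** Discard the top entry of the stack.
- **(N)** Move the top entry of the stack into the queue and start a new cluster. The next move must be (I).

When the queue is non-empty, with front entry $y$, two other moves are available.

- **(I)** Choose an item that meets $y$, meets no cell in the stack, and comes after all items already chosen at this entry of the queue. Add it to the current cluster. Append its other cell to the queue, or append $y$ if it meets only $y$.
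- **(C)** Move the front entry of the queue to the top of the stack.

A *run* is a sequence of moves that ends when the stack and the queue are both empty. Its *value* is the product of $-w^\gamma\Phi(\gamma)$ over its clusters $\gamma$.

Suppose that (N) moves a cell $x'$ and leaves the set $U$ in the stack. The ways to continue until the queue is empty correspond bijectively to the sets $\gamma$ in (3.3.2) for $x'$ and $U$. Indeed, when a cell first reaches the front, we must choose exactly those items of $\gamma$ at that cell that have not yet been chosen. When it reaches the front again, nothing can be chosen. At the end the stack contains exactly the cells of $U\cup\operatorname{supp}\gamma$.

Consequently, the sums of values of runs from all possible initial stacks satisfy (3.3.2) as formal power series in the weights, and the sum for the empty stack is $1$. These conditions determine the series uniquely, by induction on the degree and then on the height of the stack. Hence the sum $\rho$ of the values of all runs from $x$ satisfies $R(\{x\})=\rho R(\emptyset)$ formally.

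*Step 3: convergence.* The *shape* of a run is its word in the letters P, N, I, C. A run with $k$ moves (I) has at most $k$ moves (N), at most $2k$ moves (C), and exactly $k+1$ moves (P). At most two letters are possible at each step, so there are at most $2^{5k+1}$ shapes with $k$ items.

For a fixed shape, summing over the items from last to first shows that the absolute values of the runs add up to at most $\eta^k$. Thus the runs with $k$ items contribute at most $2\cdot8^{-k}$ in absolute value. The only run with $k=0$ has value $1$. Therefore the series converges absolutely, and (3.3.1) follows.

*Step 4: evaluating one shape.* Fix a shape with $k$ items. Let $\zeta_i$ record the $i$-th chosen item, the front cell $y_i$ at which it is chosen, and the appended cell $y_i'$. Put $y_0'=x$.

Each entry of the stack or the queue is a copy of some $y_j'$, and the shape determines $j$. In particular, $y_i=y'_{p(i)}$ for an index $p(i)<i$ determined by the shape. The shape also determines which items belong to the same cluster.

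We now make $\zeta_i$ random. Given $\zeta_{p(i)}$, choose an item $\alpha$ meeting $y'_{p(i)}$ with probability $|w_\alpha|/\eta$. With the remaining probability, let $\zeta_i$ be a dummy symbol; the children of a dummy are dummies. We also introduce an independent uniform sign $\tau$ for each pair consisting of a cluster and a cell. These signs are children of the constant variable $\zeta_0$.

Up to a sign determined by the shape, the sum of the values of its runs is $\eta^k$ times the expectation of the product of the following factors:

- the phase $w_\alpha/|w_\alpha|$ of each item, or $0$ for a dummy;
- the indicators of the conditions in (I), each of which compares $\zeta_i$ with one earlier $\zeta_j$;
- the signs $(-1)^{e_i'e_j}$ from (3.2.1), for two items of one cluster at a common cell;
- the factors $\tau^{e_i}$ from (3.2.1).

Each factor involves at most two variables and has modulus at most $1$, so Lemma 3.1 applies.

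We discard the shapes with $k>\lceil\log_8(4/\epsilon)\rceil$, at a cost of at most $\epsilon/4$. Only polynomially many shapes remain. Computing each expectation within $\epsilon/4$ adds an error of at most $(2/7)(\epsilon/4)$. This gives $\rho$ within $\epsilon/2$. ∎

**(3.4) Proof of Theorem 1.9.** We cut imaginary time into cells, as is usual in low temperature expansions, cf. [B+96]. Each site gets its own cell length.

Fix an integer $L\ge2$ with $2e^{-L}\le\eta/2$. Then fix $\sigma_0\ge L+1$ with $3Le^{6L}/\sigma_0\le\eta$. Let $q_v=2s\beta h_v$. By (1.3.1) and the bound $s\ge\sigma_0\kappa$,

$$q_v\ge2\sigma_0\qquad\text{and}\qquad\beta\Lambda_v\le\frac{q_v}{2\sigma_0}. \tag{3.4.1}$$

Put

$$A=\beta V-\sum_vq_vN_v,\qquad K=e^{12L}\beta\sum_v\Lambda_v+\sum_vq_v .$$

Then $Q(s)=\operatorname{tr}e^A$, $\|A\|\le K$, and $1\le K=O(\kappa S)$. Let $T\ge K^2$ be an integer, to be chosen below.

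*Step 1: the cells.* For each $v$, cut $\{1,\dots,T\}$ into consecutive intervals of length $\lceil LT/q_v\rceil$, adding any remainder to the last interval. These intervals are the cells of $v$. By (3.4.1), each site has at least two cells. For a cell $x$ of $v$ of length $\ell_x$, put $q_x=q_v\ell_x/T$. Then

$$L\le q_x\le3L,$$

and the total number of cells is at most $\sum_vq_v\le4\sigma_0\kappa S$.

*Step 2: the interaction picture.* Let $j_v(t)$ be the number of steps preceding $t$ in the cell of $v$ that contains $t$. Define

$$D=\exp\Bigl(-\frac1T\sum_vq_vN_v\Bigr),\qquad C_t=\exp\Bigl(-\frac1T\sum_vj_v(t)q_vN_v\Bigr).$$

Conjugation by $e^{-\theta N}$ fixes $Z$ and acts by

$$X\mapsto X\cosh\theta-XZ\sinh\theta,\qquad XZ\mapsto XZ\cosh\theta-X\sinh\theta .$$

The angles that occur in $C_t$ lie in $[0,3L]$. Since $Y=iXZ$, we can therefore write

$$\frac\beta T\,C_tVC_t^{-1}=\sum_Ow_{t,O}\,O,\qquad\sum_{O\text{ acts on }v}|w_{t,O}|\le e^{6L}\frac{\beta\Lambda_v}T, \tag{3.4.2}$$

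where $O$ ranges over tensor products of $X$, $Z$ and $XZ$ on one or two sites.

Taking the factors in a fixed order, let

$$M_t=\prod_O(I+w_{t,O}O),\qquad R=\operatorname{tr}\prod_{t=1}^T\bigl(C_t^{-1}M_tC_tD\bigr).$$

*Step 3: $R$ approximates $Q(s)$.* We have $\|C_t^{-1}OC_t\|\le e^{6L}$. Hence (3.4.2) gives $C_t^{-1}M_tC_t=I+\beta V/T+O(K^2/T^2)$, and so

$$C_t^{-1}M_tC_tD=e^{A/T}(I+E_t),\qquad\|E_t\|=O(K^2/T^2).$$

Expand the product over $t$ and apply Hölder's inequality for Schatten norms to each term. Since $A$ is Hermitian, $\|e^{A/T}\|_T^T=\operatorname{tr}e^A$. It follows that

$$\Bigl|\frac R{Q(s)}-1\Bigr|\le\prod_t(1+\|E_t\|)-1=O(K^2/T).$$

By (1.3.1) we have $S\ge1/\kappa$. So, assuming as we may that $\delta\le1$, some $T=O(K^2\kappa/\delta)$ ensures

$$\bigl|\ln|R|-\ln Q(s)\bigr|\le\delta S/2 .$$

*Step 4: $R$ comes from a cell model.* We have $C_1=I$, and we put $C_{T+1}=I$. Then

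$$R=\operatorname{tr}\prod_{t=1}^T\bigl(M_t\cdot C_tDC_{t+1}^{-1}\bigr).$$

On site $v$, the operator $C_tDC_{t+1}^{-1}$ is the identity unless a cell $x$ of $v$ ends at $t$. In that case it equals

$$e^{-q_xN_v}=|0\rangle\langle0|+e^{-q_x}\,X|0\rangle\langle0|X. \tag{3.4.3}$$

We introduce two kinds of items.

- For each pair $(t,O)$ there is an item of weight $w_{t,O}$. It meets the cells containing $t$ on the sites where $O$ acts, and it carries the corresponding tensor factors of $O$.
- For each cell $x$ there is a *link* of weight $e^{-q_x}$. It meets $x$ and the cyclically next cell of the same site, and it carries $X$ in both.

In each cell, the incoming link comes first and the outgoing link last. The other items are ordered as in the product.

Now expand every $M_t$ and every factor (3.4.3). Each term is a tensor product over the sites, and the projections $|0\rangle\langle0|$ split its trace into one matrix element for each cell. Thus $R$ is exactly the sum defined in (3.2).

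By (3.4.1) and (3.4.2), the absolute weights of the items meeting a cell $x$ of site $v$ add up to at most

$$2e^{-L}+\ell_xe^{6L}\frac{\beta\Lambda_v}T\le2e^{-L}+3Le^{6L}\frac{\beta\Lambda_v}{q_v}\le\eta .$$

The model has $O(n^2T)$ items. Lemma 3.3 with $\epsilon=\delta/(8\sigma_0\kappa)$ gives $\ln|R|$ within $\delta S/2$ in polynomial time. Together with Step 3, this gives $G(s)$ within $\delta$. ∎

## 4. Proof of Theorem 1.7

The argument is Asano's contraction method [As70]; see also [SF71] and [W+26].

Call an operator $A$ on $(\mathbb C^2)^{\otimes n}$ *stable* if its symbol

$$\sum_{a,b\in\{0,1\}^n}\langle a|A|b\rangle\,x^ay^b$$

has no zeros in the open unit polydisc. The identity on one site has symbol $1+xy$, so tensoring with it preserves stability.

**(4.1) Stable factors.** By (1.1.1), $V$ is a sum of terms $V_1,\dots,V_k$. Each has the form $h^xX+h^yY$, or is a non-negative multiple of $ZZ\pm XX\pm YY$. We check that $e^{tV_i}$ is stable for $t\ge0$.

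For a one-site term, the symbol is proportional to $1+xy+\tau(x+y)$ with $0\le\tau<1$, after rotating $x$ and $y$. It vanishes only if $1+\tau x=-y(x+\tau)$. This is impossible in the open bidisc, because $|1+\tau x|>|x+\tau|$ for $|x|<1$.

For the two-site terms, $ZZ+XX+YY$ equals twice the swap minus $I$, and

$$ZZ+XX-YY=2|\omega\rangle\langle\omega|-I,\qquad|\omega\rangle=|00\rangle+|11\rangle .$$

The other two sign patterns follow by conjugating one site by $Z$. In all four cases, after renaming the variables and changing their signs, the symbol of the exponential is proportional to

$$(1+z_1z_3)(1+z_2z_4)+\tau(1+z_1z_4)(1+z_2z_3),\qquad\tau\ge0 .$$

If $\tau=0$, there are no zeros in the polydisc. If $\tau>0$, a zero would make the cross-ratio of $z_1,z_2,-1/z_3,-1/z_4$ negative. These four points would then lie on a circle of the Riemann sphere, with the first pair separating the second. This is impossible: the part of that circle inside the unit disc is connected, contains $z_1$ and $z_2$, and contains neither of the other two points.

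**(4.2) Contraction.** Suppose that $a+bx+cy+dxy\ne0$ for $|x|,|y|<1$. Setting $x=y$ shows that $a\ne0$ and $|d|\le|a|$. Hence $a+dz\ne0$ for $|z|<1$.

Take the product of the symbols of stable operators $A_1,\dots,A_l$, written in disjoint sets of variables. Apply the above replacement to each column variable of $A_i$ and the corresponding row variable of $A_{i+1}$, cyclically. We conclude that

$$\operatorname{tr}(A_1DA_2D\cdots A_lD)\ne0\qquad\text{whenever}\quad D=\bigotimes_v\operatorname{diag}(1,z_v)\ \text{ with all }|z_v|<1 .$$

For $\Re s>0$, we may take $z_v=\exp\bigl(-2s\beta h_v/(kT)\bigr)$. By the Lie product formula, the non-vanishing functions

$$\operatorname{tr}\Bigl(\prod_{i=1}^ke^{\beta V_i/T}D\Bigr)^T$$

converge to $Q(s)$ locally uniformly as $T\to\infty$. Since $Q(s)>0$ for real $s$, Hurwitz's theorem shows that $Q$ has no zeros in the half-plane. ∎

## References

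[As70] T. Asano, Theorems on the partition functions of the Heisenberg ferromagnets, *J. Phys. Soc. Japan* 29 (1970), 350–359.

[Ba16] A. Barvinok, *Combinatorics and Complexity of Partition Functions*, Springer, 2016.

[BS17] A. Barvinok and P. Soberón, Computing the partition function for graph homomorphisms, *Combinatorica* 37 (2017), 633–650.

[B+96] C. Borgs, R. Kotecký and D. Ueltschi, Low temperature phase diagrams for quantum perturbations of classical spin systems, *Comm. Math. Phys.* 181 (1996), 409–446.

[Br15] S. Bravyi, Monte Carlo simulation of stoquastic Hamiltonians, *Quantum Inf. Comput.* 15 (2015), 1122–1140.

[B+08] S. Bravyi, D. DiVincenzo and D. Loss, Polynomial-time algorithm for simulation of weakly interacting quantum spin systems, *Comm. Math. Phys.* 284 (2008), 481–507.

[BG17] S. Bravyi and D. Gosset, Polynomial-time classical simulation of quantum ferromagnets, *Phys. Rev. Lett.* 119 (2017), 100503.

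[GK71] C. Gruber and H. Kunz, General properties of polymer systems, *Comm. Math. Phys.* 22 (1971), 133–161.

[H+20] A. Harrow, S. Mehraban and M. Soleimanifar, Classical algorithms, correlation decay, and complex zeros of partition functions of quantum many-body systems, *Proc. 52nd ACM STOC* (2020), 378–386.

[Ki23] R. King, An improved approximation algorithm for Quantum Max-Cut on triangle-free graphs, *Quantum* 7 (2023), 1180.

[L+19] J. Liu, A. Sinclair and P. Srivastava, The Ising partition function: zeros and deterministic approximation, *J. Stat. Phys.* 174 (2019), 287–315.

[MH21] R. Mann and T. Helmuth, Efficient algorithms for approximating quantum partition functions, *J. Math. Phys.* 62 (2021), 022201.

[PR17] V. Patel and G. Regts, Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials, *SIAM J. Comput.* 46 (2017), 1893–1919.

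[Pi81] G. Pisier, Remarques sur un résultat non publié de B. Maurey, *Séminaire d'Analyse Fonctionnelle 1980–1981*, École Polytechnique, Exp. V.

[SF71] M. Suzuki and M. E. Fisher, Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models, *J. Math. Phys.* 12 (1971), 235–246.

[W+26] B. Wong, S. Bravyi, D. Gosset and Y. Liu, Lee–Yang tensors and Hamiltonian complexity, preprint, 2026.

[YZ26] Y. Yin and X. Zhang, Deterministic approximate counting beyond bounded degree, preprint arXiv:2611.41741, 2026.
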